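\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Int}{int}

\title[Three-Dimensional Tverberg Counterexamples]{Three-Dimensional Counterexamples to the Topological Tverberg Conjecture via Pascal's Rule}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The topological Tverberg conjecture asserted that every continuous map from the $(q-1)(d+1)$-simplex to $\R^d$ identifies points from $q$ pairwise disjoint faces. It is true when $q$ is a prime power. For all other $q$, the counterexamples obtained from the Mabillard--Wagner Whitney trick require $d\geq 2q$. No case with $2\leq d\leq 11$ had been decided for such $q$, and Blagojevi\'c, Frick, and Ziegler conjectured that the statement survives for $d\leq q$. We show that it fails in \emph{every} dimension $d\geq 3$ for \emph{every} $q$ that is not a prime power. This settles the problem except in the plane. The proof uses neither equivariant obstruction theory nor a Whitney trick. We write down chain-level counterexamples in $\R^3$ whose degrees are binomial coefficients, combine them into one of degree one, and deform the latter into a continuous map.
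\end{abstract}

\maketitle

\section{Introduction}

\subsection{A History of the Low-Dimensional Problem}
Fix an integer $q\geq 2$. A \emph{Tverberg partition} for a map $f$ from a simplicial complex to $\R^d$ is a collection of $q$ pairwise disjoint faces whose images share a point. Tverberg \cite{Tv} proved in 1966 that every affine map from the simplex of dimension $N(q,d):=(q-1)(d+1)$ to $\R^d$ has one. In the following decade, B\'ar\'any asked whether continuity alone would suffice.

\begin{conjecture}\label{conj}
Every continuous map $f:\Delta^{N(q,d)}\to\R^d$ has a Tverberg partition.
\end{conjecture}

For $d=1$ this follows from the intermediate value theorem. In general dimensions it was proved for $q=2$ by Bajm\'oczy and B\'ar\'any \cite{BB}, for primes by B\'ar\'any, Shlosman, and Sz\H{u}cs \cite{BSS}, and for prime powers by \"Ozaydin \cite{Oz} (see also Volovikov \cite{Vo}):

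\begin{theorem}[Topological Tverberg]\label{thm:TT}
Conjecture \ref{conj} holds for all $d$ when $q$ is a prime power.
\end{theorem}

\"Ozaydin also showed that the equivariant obstruction behind Theorem \ref{thm:TT} vanishes for all other $q$. Mabillard and Wagner \cite{MW} developed a $q$-fold Whitney trick which converts such vanishing into maps without $q$-fold intersections, provided that the faces have codimension at least three. Frick \cite{Fr, BFZ} combined this with the constraint method of Gromov \cite{Gr} and of Blagojevi\'c, Frick, and Ziegler \cite{BFZ14}, and so disproved the conjecture for all non-prime-powers $q$ and all $d\geq 3q+1$. The range was extended to $d\geq 3q$ in \cite{MW}. Avvakumov, Mabillard, Skopenkov, and Wagner then treated codimension two and reached $d\geq 2q+1$ \cite[Theorem 1.1]{AMSW}, and $d\geq 2q$ with a refinement (see \cite[Section 4]{BFZ}). The smallest of these counterexamples is a map $\Delta^{65}\to\R^{12}$, with $q=6$. Later work has enlarged the simplex when $d$ is large compared to $q$ \cite{AKS}, and has adapted the codimension two argument to faces of unequal dimensions \cite{BFS}.

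The restriction on $d$ is inherent in these methods. At a generic Tverberg point the codimensions of the $q$ faces add up to $d$, so they can all be at least two only if $d\geq 2q$. The cancellation of $q$-fold points already fails in codimension one \cite{AMSW}, and when $d<q$ some faces have codimension zero. Blagojevi\'c, Frick, and Ziegler proposed, as part of \cite[Conjecture 5.5]{BFZ}, that Conjecture \ref{conj} is true whenever $d\leq q$.

\subsection{A Chain-Level Perspective}
We show here that counterexamples exist in $\R^3$, and hence in all higher dimensions, however large the non-prime-power $q$ may be (Theorems \ref{thm:main} and \ref{thm:higher}). In Section \ref{sec:chain} we replace continuous maps by chain maps, which we allow to send a vertex to a $0$-chain of any total multiplicity, called the degree. The degrees of suitable chain maps without Tverberg points form a subgroup of $\Z$. We prove that this subgroup contains $\binom{n}{q-1}$ for all $q\leq n\leq 2q-2$ (Theorem \ref{thm:binomial}), so that it contains $1$ unless $q$ is a prime power. We also prove that degree one can be realized by a continuous map (Theorem \ref{thm:realize}). The first of these results comes from an explicit construction (Section \ref{sec:pascal}), and the second from the Hurewicz theorem and general position (Section \ref{sec:top}).

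Several ingredients have precedents. Chain maps have been used in place of continuous maps to prove non-embeddability results, notably by Goaoc, Pat\'ak, Pat\'akov\'a, Tancer, and Wagner \cite{GPPTW}. Combining coprime multiples goes back to \"Ozaydin \cite{Oz}, and binomial coefficients play this role for equivariant self-maps of spheres in \cite{AKS}. The use of the Hurewicz theorem on full-dimensional faces and the reduction to the $d$-skeleton are due to Sch\"oneborn and Ziegler \cite{SZ}. Our pigeonhole arguments are in the spirit of the constraint method \cite{BFZ14}.

\section{Counterexamples in Dimension Three and Above}

Our main result is the following.

\begin{theorem}\label{thm:main}
If $q$ is not a prime power, then there is a piecewise linear map $f:\Delta^{4(q-1)}\to\R^3$ such that $f(\sigma_1)\cap\cdots\cap f(\sigma_q)=\emptyset$ for all pairwise disjoint faces $\sigma_1,\ldots,\sigma_q$.
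\end{theorem}

For $q=6$ this is a map $\Delta^{20}\to\R^3$. Taking joins gives counterexamples in all higher dimensions, with one vertex to spare for every four dimensions added.

\begin{theorem}\label{thm:higher}
If $q$ is not a prime power and $d\geq 3$, then there is a continuous map $\Delta^{N(q,d)+\lfloor (d-3)/4\rfloor}\to\R^d$ without a Tverberg partition.
\end{theorem}

Restricting this map to a face and invoking Theorem \ref{thm:TT}, we obtain:

\begin{corollary}\label{cor:iff}
For each $d\geq 3$, Conjecture \ref{conj} holds if and only if $q$ is a prime power.
\end{corollary}

\subsection{Some Interpretations}\label{sec:interp}
Let $T(q,d)$ be the least $n$ for which every continuous map $\Delta^n\to\R^d$ has a Tverberg partition. When $q$ is not a prime power, Theorem \ref{thm:higher} says that
\begin{equation}\label{eq:T}
T(q,d)\geq N(q,d)+\left\lfloor \frac{d+1}{4}\right\rfloor .
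\end{equation}
This contradicts \cite[Conjecture 5.5]{BFZ} throughout the range $3\leq d\leq q$. For comparison, the excess over $N(q,d)$ given by \cite{AKS} is about $d/(q+1)$ for large $d$.

The Winding Number Conjecture of \cite{SZ} implies Conjecture \ref{conj} for the same $q$ and $d$, so it too fails for all non-prime-powers and all $d\geq 3$. Finally, index $q$ points with disjoint supports by an abelian group of order $q$. Simon \cite[Lemma 3.1]{Si} observed that they give a Tverberg partition exactly when all non-trivial Fourier coefficients of their images vanish, and he showed that many of these coefficients can be annihilated for arbitrary $q$. By Theorem \ref{thm:main}, annihilating all of them at $N(q,d)$ can be impossible with just three coordinate functions, for any such group whose order is not a prime power.

\section{A Chain-Level Approach}\label{sec:chain}

From now on $m=q-1$, and $\Delta=\Delta^{4m}$ is the simplex with $4m+1$ vertices. Faces are identified with their vertex sets. ``Simply connected'' includes being non-empty and path-connected.

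We regard the augmented integral chain complex of a simplex as the exterior algebra on its vertices. Thus a monomial $y_0y_1\cdots y_k$ is an oriented $k$-simplex, $1$ is the empty simplex, and $\partial$ is the graded derivation with $\partial y=1$ for each vertex $y$. A \emph{linear chain} is an element of the corresponding algebra whose generators are all the points of $\R^3$. It \emph{lies in} a set $X\subseteq\R^3$ if $X$ contains the convex hull of each of its monomials. The points in a monomial need not be affinely independent.

A \emph{model of degree $k\in\Z$} consists of a compact set $B\subset\R^3$, a subset $X_\sigma\subseteq B$ for each non-empty face $\sigma$ of $\Delta$, and a chain map $c$ from the augmented chains of $\Delta$ to linear chains, such that:
\begin{itemize}
\item[(M1)] $X_\sigma\subseteq X_{\sigma'}$ whenever $\sigma\subseteq\sigma'$;
\item[(M2)] $X_{\sigma_1}\cap\cdots\cap X_{\sigma_q}=\emptyset$ whenever $\sigma_1,\ldots,\sigma_q$ are pairwise disjoint;
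\item[(M3)] each set $\Omega_\sigma:=X_\sigma\cup(\R^3\setminus B)$ is simply connected;
\item[(M4)] each $c(\sigma)$ lies in $X_\sigma$, and $c(1)=k$.
\end{itemize}
The sets $X_\sigma$ need be neither open nor closed. The equation $c(1)=k$ says that every vertex is sent to a $0$-chain with coefficient sum $k$. Condition (M3) will provide the room needed to turn $c$ into a continuous map.

Our two technical results make no assumption on the prime factors of $q$.

\begin{theorem}\label{thm:binomial}
For each $n$ with $m<n\leq 2m$, there is a model of degree $\binom{n}{m}$.
\end{theorem}

\begin{theorem}\label{thm:realize}
If $q\geq 4$ and there is a model of degree $1$, then there is a piecewise linear map $\Delta\to\R^3$ without a Tverberg partition.
\end{theorem}

The advantage of models over maps is that they can be added and subtracted.

\begin{lemma}\label{lem:group}
If there are models of degrees $k$ and $k'$, then there is one of degree $tk+t'k'$ for all $t,t'\in\Z$.
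\end{lemma}

\begin{proof}
Translate the two models so that $B\subset\{x_1<-1\}$ and $B'\subset\{x_1>1\}$, and take $B\cup B'$, the sets $X_\sigma\cup X'_\sigma$, and the chain map $tc+t'c'$. Only (M3) needs comment. The set in question is the union of its relatively open subsets $\Omega_\sigma\cap\{x_1<1\}$ and $\Omega'_\sigma\cap\{x_1>-1\}$. These are homeomorphic to $\Omega_\sigma$ and $\Omega'_\sigma$ and meet in the slab $\{|x_1|<1\}$, so van Kampen's theorem applies.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:higher}}
Theorems \ref{thm:binomial} and \ref{thm:realize} are proved in Sections \ref{sec:pascal} and \ref{sec:top}. We first deduce the main results from them.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Vandermonde's identity gives
\begin{equation}\label{eq:vdm}
\binom{q+i}{m}=\sum_{l=0}^{i}\binom{i}{l}\binom{q}{l+1}\qquad(0\leq i\leq m-1).
\end{equation}
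This system is unitriangular, so the numbers $\binom{n}{m}$ with $m<n\leq 2m$ have the same greatest common divisor as $\binom{q}{1},\ldots,\binom{q}{q-1}$. Given a prime $p$, write $q=p^at$ with $p\nmid t$. As $q$ is not a prime power we have $1\leq p^a<q$, and $\binom{q}{p^a}\equiv t\not\equiv 0\pmod p$ by Lucas' theorem. The greatest common divisor is therefore $1$. Theorem \ref{thm:binomial} and Lemma \ref{lem:group} give a model of degree $1$, and Theorem \ref{thm:realize} applies because $q\geq 6$.
\end{proof}

When $q=6$, for instance, one can use $6\binom{6}{5}+\binom{7}{5}-\binom{8}{5}=1$.

\begin{proof}[Proof of Theorem \ref{thm:higher}]
We use the standard join construction (cf.\ \cite[Proposition 2.5]{dL} and \cite[Lemma 5.2]{BFZ}). Given $f:\Delta^n\to\R^d$ and $f':\Delta^{n'}\to\R^{d'}$, map $\Delta^n*\Delta^{n'}$ to $\R^{d+d'+1}$ by
\[
tx+(1-t)x'\mapsto \big(tf(x),\,(1-t)f'(x'),\,t\big).
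\]
Points with the same image have the same $t$. Hence a Tverberg partition for the join gives one for $f$ if $t>0$, and one for $f'$ if $t=0$.

Write $d+1=4k+l$ with $0\leq l\leq 3$. Take the join of $k$ copies of the map of Theorem \ref{thm:main} and $l$ copies of the map $\Delta^{m-1}\to\R^0$, whose domain has fewer than $q$ vertices. The result is a map to $\R^d$ without a Tverberg partition. Its domain has $k(4m+1)+lm=N(q,d)+k$ vertices, and $k-1=\lfloor(d-3)/4\rfloor$.
\end{proof}

\section{Models from Pascal's Rule}\label{sec:pascal}

In this section we prove Theorem \ref{thm:binomial}. Fix $n$ with $m<n\leq 2m$, and split the vertices of $\Delta$ as
\[
A_1\sqcup A_2\sqcup U\sqcup\{v\},\qquad |A_1|=|A_2|=m,\qquad U=\{u_1,\ldots,u_{2m}\}.
\]
Let $\overline{\Delta}$ be the simplex on $U\cup\{v,a_1,a_2\}$, and let $\pi:\Delta\to\overline{\Delta}$ be the simplicial map which collapses each $A_i$ to $a_i$. We write faces of $\overline{\Delta}$ as $\tau\rho$, with $\tau\subseteq U\cup\{v\}$ and $\rho\subseteq\{a_1,a_2\}$. If $\tau_1\rho_1,\ldots,\tau_q\rho_q$ are the images of $q$ pairwise disjoint faces of $\Delta$, then
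\begin{equation}\label{eq:disjoint}
\text{the $\tau_i$ are pairwise disjoint, and }\rho_1\cap\cdots\cap\rho_q=\emptyset,
\end{equation}
because $|A_1|=|A_2|<q$. We shall define sets $X_{\tau\rho}$ and a chain map $c$ for $\overline{\Delta}$. The model for $\Delta$ is then given by the sets $X_{\pi(\sigma)}$ and the chain map $c\circ\pi_\#$.

The idea is to send the triangle $va_1a_2$ to a polygon $D$, at whose points a Tverberg partition would require a perfect matching of $U$. Certain sides of $D$ correspond to splittings of $U$ into two halves, and each of these contributes $1$ to the degree. Inside $D$ we merge the associated complete bipartite graphs two at a time, following Pascal's rule, until we reach a graph with no perfect matching.

\subsection{A Tree of Weighted Graphs}
Consider the binary words $\omega$ of length $|\omega|\leq n$. The empty word $\varnothing$ is the \emph{root}, the words of length $n$ are \emph{leaves}, and all shorter words, including the root, are \emph{inner}. For inner $\omega$ put $u_\omega:=u_{|\omega|+1}$. A leaf is \emph{balanced} if it has exactly $m$ ones. The set $\mathcal{W}$ of balanced leaves has $\binom{n}{m}$ elements.

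Let $\mathbf{e}_0,\mathbf{e}_1$ be the standard basis of $\Z^2$. For each word $\omega$ define $p_\omega:U\to\Z^2$ and antisymmetric edge weights $w_\omega$ by
\[
p_\omega(u_i)=\begin{cases}\mathbf{e}_{\omega_i}& i\leq|\omega|,\\ \mathbf{e}_0+\mathbf{e}_1&|\omega|<i\leq n,\\ \mathbf{e}_0& i>n,\end{cases}
\qquad\quad w_\omega(uu')=\det\big(p_\omega(u),p_\omega(u')\big).
\]
A \emph{label} is either the vertex $v$ or an edge $uu'$ with both ends in $U$. Set $w_\omega(v)=1$ for all $\omega$. Bilinearity of the determinant shows that for each inner $\omega$ and each label $\lambda$,
\begin{equation}\label{eq:pascal}
\begin{aligned}
w_\omega(\lambda)&=w_{\omega0}(\lambda)+w_{\omega1}(\lambda)&&\text{if }u_\omega\in\lambda,\\
w_\omega(\lambda)&=w_{\omega0}(\lambda)=w_{\omega1}(\lambda)&&\text{if }u_\omega\notin\lambda.
\end{aligned}
\end{equation}
For a leaf $\omega$, define $\omega(u)\in\{0,1\}$ by $p_\omega(u)=\mathbf{e}_{\omega(u)}$, and let $U^\epsilon_\omega=\{u\in U\mid\omega(u)=\epsilon\}$ for $\epsilon=0,1$. Then
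\begin{equation}\label{eq:leaf}
w_\omega(uu')=\omega(u')-\omega(u),
\end{equation}
and $\omega$ is balanced exactly when $|U^0_\omega|=|U^1_\omega|=m$.

Let $G_\omega$ be the graph on $U$ formed by the edges with $w_\omega\neq 0$. If $\omega$ is an unbalanced leaf, then $G_\omega$ is bipartite with parts of different sizes, so it has no perfect matching. The same is true of $G_\varnothing$, whose parts have sizes $n>m$ and $2m-n$.

\subsection{The Polygon}
Assign to each word a list of symbols by
\[
\ell(\omega)=\begin{cases}(L_\omega,R_\omega)&\text{if $\omega$ is a balanced leaf,}\\ (L_\omega,K_\omega,R_\omega)&\text{if $\omega$ is an unbalanced leaf,}\\ (\ell(\omega0),P_\omega,\ell(\omega1))&\text{if $\omega$ is inner.}\end{cases}
\]
Place the entries of $\ell(\varnothing)$, followed by one more point $K_\varnothing$, in this order on a circle, and let $D$ be their convex hull. For inner $\omega$, let $L_\omega:=L_{\omega0}$ and $R_\omega:=R_{\omega1}$ be the first and last entries of $\ell(\omega)$. For every word put $J_\omega=L_\omega R_\omega$. These segments cut $D$ into one pentagon $L_{\omega0}R_{\omega0}P_\omega L_{\omega1}R_{\omega1}$ for each inner word, and one triangle $L_\omega K_\omega R_\omega$ for the root and for each unbalanced leaf. We use the following terms (see Figure \ref{fig}).

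\begin{itemize}
\item The \emph{spines} are the closed sides $J_\omega$ of $D$ with $\omega\in\mathcal{W}$. They are pairwise disjoint.
\item The \emph{corners} are the vertices $P_\omega$ and $K_\omega$. Each side of $D$ which is not a spine joins a corner to an $L$-vertex or to an $R$-vertex.
\item The \emph{$1$-walls} are the sides joining a corner to an $L$-vertex, together with the diagonals $L_{\omega0}L_{\omega1}$. The \emph{$2$-walls} are the sides joining a corner to an $R$-vertex, together with the diagonals $R_{\omega0}R_{\omega1}$.
\item The \emph{crossing} $x_\omega$ is the point where $L_{\omega0}L_{\omega1}$ meets $R_{\omega0}R_{\omega1}$.
\end{itemize}
The pentagons have disjoint interiors, so a $1$-wall can meet a $2$-wall only at a corner or a crossing.

\begin{figure}[ht]
\begin{tikzpicture}[scale=1.25]
\coordinate (L0) at (-1,0); \coordinate (R1) at (1,0);
\coordinate (R0) at (-1.5,1.4); \coordinate (L1) at (1.5,1.4);
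\coordinate (P) at (0,2.1); \coordinate (x) at (0,0.56);
\draw[dotted] (R0)--node[left]{$J_{\omega0}$}(L0)--node[below]{$J_\omega$}(R1)--node[right]{$J_{\omega1}$}(L1);
\draw[thick] (L0)--(L1)--(P);
\draw[thick,dashed] (R1)--(R0)--(P);
\foreach \z in {L0,R0,P,L1,R1,x} \fill (\z) circle (1.2pt);
\node[below left] at (L0) {$L_{\omega0}$}; \node[below right] at (R1) {$R_{\omega1}$};
\node[left] at (R0) {$R_{\omega0}$}; \node[right] at (L1) {$L_{\omega1}$};
\node[above] at (P) {$P_\omega$}; \node at (0,0.8) {$x_\omega$};
\end{tikzpicture}
\caption{The pentagon of an inner word. The $1$-walls are solid and the $2$-walls are dashed.}\label{fig}
\end{figure}

To each corner $y$ we attach a graph $G(y)$ on $U$. Let $G(K_\omega)=G_\omega$, and let $G(P_\omega)$ consist of all edges not containing $u_\omega$. \emph{None of these graphs has a perfect matching.}

Now let $B=D\times[-1,1]$, with halves $B^0=D\times[-1,0]$ and $B^1=D\times[0,1]$, and identify $D$ with $D\times\{0\}$. For $\omega\in\mathcal{W}$, let $M^0_\omega$ and $M^1_\omega$ be the points at heights $-\frac12$ and $\frac12$ on the vertical line through the midpoint of $J_\omega$. The \emph{fin} $F^\epsilon_\omega$ is the closed triangle $M^\epsilon_\omega L_\omega R_\omega$ with the spine $J_\omega$ removed. The fins are pairwise disjoint subsets of $\partial B\setminus D$. Finally, for $\omega\in\mathcal{W}$ let $j_\omega$ be the chain map which sends the edge $a_1a_2$ to the spine:
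\[
j_\omega(1)=1,\qquad j_\omega(a_1)=L_\omega,\qquad j_\omega(a_2)=R_\omega,\qquad j_\omega(a_1a_2)=J_\omega .
\]

\subsection{The Sets $X_{\tau\rho}$}
Call $\tau\subseteq U\cup\{v\}$ \emph{large} if $|\tau|\geq 2$ and $\tau$ is not a label. We decide whether a point $y\in B$ belongs to $X_{\tau\rho}$ by the following rules, exactly one of which applies to $y$.

\begin{itemize}
\item[(R1)] If $y$ lies neither in $D$ nor in a fin, then $y\in X_{\tau\rho}$ iff $|\tau|\geq 2$.
\item[(R2)] If $y\in F^\epsilon_\omega$, then $y\in X_{\tau\rho}$ iff $\tau$ meets $U^\epsilon_\omega$.
\item[(R3)] If $y$ lies on a spine $J_\omega$, then $y\in X_{\tau\rho}$ iff $y$ lies in the simplex $j_\omega(\rho)$, which is empty when $\rho$ is.
\item[(R4)] If $y\in D$ lies on no spine, then $y\in X_{\tau\rho}$ iff either $\tau$ is large, or $\tau$ is a label and one of the following holds:
\begin{itemize}
\item[(a)] $y$ is a corner, and $\tau$ is $v$ or an edge of $G(y)$;
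\item[(b)] $y$ is not a corner, and $\rho=\{a_1,a_2\}$;
\item[(c)] $y$ is a crossing $x_\omega$, $u_\omega\in\tau$, and $\rho\neq\emptyset$;
\item[(d)] $y$ lies on an $i$-wall and is neither a corner nor a crossing, $\rho=\{a_i\}$, and in case $\tau=v$ also $y\in\partial D$.
\end{itemize}
\end{itemize}

\begin{lemma}\label{lem:M12}
Conditions \textup{(M1)} and \textup{(M2)} hold.
\end{lemma}

\begin{proof}
Each rule is preserved by enlarging $\rho$; for (d), use (b). Each is also preserved by enlarging $\tau$, since a proper superset of a label or of a large set is large. This gives (M1).

For (M2), suppose that $y$ lies in all of the $X_{\tau_i\rho_i}$, where the $\tau_i\rho_i$ satisfy \eqref{eq:disjoint}. Under (R1) the $\tau_i$ would need $2q=2m+2$ vertices, while only $2m+1$ are available. Under (R2) they would need $q$ vertices from a set of size $m$. Under (R3) all the $\rho_i$ would have a common element.

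Under (R4), every $\tau_i$ other than $v$ has at least two elements. Counting vertices again, one of the $\tau_i$ is $v$ and the other $m$ form a perfect matching of $U$. In particular, all of them are labels. Then $y$ is not a corner, because $G(y)$ has no perfect matching. If $y=x_\omega$, then only one $\tau_i$ contains $u_\omega$. The corresponding $\rho_i$ is non-empty and all the others equal $\{a_1,a_2\}$, which contradicts \eqref{eq:disjoint}. Any remaining $y$ lies on walls of at most one type, so by (b) and (d) all the $\rho_i$ contain $a_1$ or all contain $a_2$. This contradicts \eqref{eq:disjoint} once more.
\end{proof}

\begin{lemma}\label{lem:M3}
Condition \textup{(M3)} holds.
\end{lemma}

\begin{proof}
All the sets below are unions of open simplices of one triangulation of $\R^3$. Such a set deformation retracts onto the subcomplex of the barycentric subdivision spanned by the barycenters of its simplices. Passing to this subcomplex respects intersections and unions of relatively closed subsets. We may therefore apply van Kampen's theorem to closed covers.

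Write $X=X_{\tau\rho}$, $\Omega=X\cup(\R^3\setminus B)$, and $E=\Omega\setminus\Int B$. Since $B$ is convex and $E$ contains $\R^3\setminus B$, pushing radially outward shows that $E\simeq S^2$. So $E$ is simply connected.

If $|\tau|\leq 1$ and $\tau\rho\neq va_1a_2$, then $X\subseteq\partial B$, and so $\Omega=E$. If $\tau\rho=va_1a_2$, then $X=D$, and $\Omega$ is obtained from $E$ by attaching a disk along its boundary. In both cases we are done.

Now let $|\tau|\geq2$, and put $X^\epsilon=X\cap B^\epsilon$. By (R1), $X^\epsilon$ contains the interior of the convex set $B^\epsilon$, so it is star-shaped. We make two observations.

\smallskip
(i) \emph{The set $H^\epsilon:=X^\epsilon\cap\partial B$ is path-connected.} It contains the horizontal facet of $B$ that lies in $B^\epsilon$. Each fin is either contained in $X$ or disjoint from it. So any point of $H^\epsilon$ which is not in the relative interior of a spine can be moved vertically to that facet within $H^\epsilon$. If $H^\epsilon$ contains an interior point of a spine, then by (R3) it contains the whole spine, and we first move to an endpoint.

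\smallskip
(ii) \emph{Every point of $X\cap D$ can be joined to $\partial D$ within $X\cap D$.} If $\tau$ is large or $\rho=\{a_1,a_2\}$, then $X\cap D$ contains $D\setminus\partial D$ and meets $\partial D$, and the claim is clear. Otherwise $\tau$ is an edge in $U$ and $|\rho|\leq1$. If $\rho=\emptyset$, then $X\cap D$ consists of corners. If $\rho=\{a_1\}$, then each point of $X\cap D$ not on $\partial D$ lies on a diagonal $L_{\omega0}L_{\omega1}$. This closed diagonal lies in $X$, with the possible exception of the single point $x_\omega$, so we can move along it to one of its ends. The case $\rho=\{a_2\}$ is symmetric.

\smallskip
Since $E\cap X^0=H^0$, the set $E\cup X^0$ is simply connected by (i). Its intersection with $X^1$ is $H^1\cup(X\cap D)$, which is path-connected by (i) and (ii). Hence $\Omega=E\cup X^0\cup X^1$ is simply connected.
\end{proof}

\subsection{The Chain Map}
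We first construct some chains in the polygon. This is the step which uses \eqref{eq:pascal}.

\begin{lemma}\label{lem:planar}
For each oriented label $\lambda$ and each $\rho\in\{1,a_1,a_2,a_1a_2\}$, there is a linear $|\rho|$-chain $s_\lambda(\rho)$ lying in $X_{\lambda\rho}\cap D$ such that, with $s_\lambda$ extended linearly,
\begin{equation}\label{eq:s}
\partial s_\lambda(\rho)+s_\lambda(\partial\rho)=\sum_{\omega\in\mathcal{W}}w_\omega(\lambda)\,j_\omega(\rho).
\end{equation}
\end{lemma}

\begin{proof}
Write $w_\omega$ for $w_\omega(\lambda)$. For inner $\omega$, set
\[
S_\omega=\begin{cases}
w_{\omega0}\,L_{\omega0}R_{\omega0}R_{\omega1}+w_{\omega1}\,L_{\omega0}L_{\omega1}R_{\omega1}&\text{if }u_\omega\in\lambda,\\
w_\omega\,(L_{\omega0}R_{\omega0}P_\omega+L_{\omega0}P_\omega L_{\omega1}+L_{\omega0}L_{\omega1}R_{\omega1})&\text{if }u_\omega\notin\lambda.
\end{cases}
\]
By \eqref{eq:pascal},
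\[
\partial S_\omega=w_{\omega0}J_{\omega0}+w_{\omega1}J_{\omega1}-w_\omega J_\omega+
\begin{cases}
w_{\omega1}\,L_{\omega0}L_{\omega1}+w_{\omega0}\,R_{\omega0}R_{\omega1}&\text{if }u_\omega\in\lambda,\\
w_\omega\,(P_\omega L_{\omega1}+R_{\omega0}P_\omega)&\text{if }u_\omega\notin\lambda.
\end{cases}
\]
For the root and for each unbalanced leaf, set $C_\omega=w_\omega\,L_\omega K_\omega R_\omega$, so that
\[
\partial C_\omega=-w_\omega J_\omega+w_\omega(L_\omega K_\omega+K_\omega R_\omega).
\]
Define
\[
s_\lambda(a_1a_2)=\sum_{\omega\text{ inner}}S_\omega+\sum_{\omega\text{ unbalanced leaf}}C_\omega-C_\varnothing .
\]
In its boundary the terms $w_\omega J_\omega$ cancel, except those of the balanced leaves. All other terms are walls. Thus
\begin{equation}\label{eq:top}
\partial s_\lambda(a_1a_2)=\sum_{\omega\in\mathcal{W}}w_\omega J_\omega+s_\lambda(a_1)-s_\lambda(a_2),
\end{equation}
where we define $s_\lambda(a_1)$ to be the sum of the $1$-wall terms, and $-s_\lambda(a_2)$ the sum of the $2$-wall terms. Applying $\partial$ to \eqref{eq:top} shows that we may define
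\begin{equation}\label{eq:zero}
s_\lambda(1):=\sum_{\omega\in\mathcal{W}}w_\omega L_\omega-\partial s_\lambda(a_1)=\sum_{\omega\in\mathcal{W}}w_\omega R_\omega-\partial s_\lambda(a_2).
\end{equation}
Then $\partial s_\lambda(1)=\sum_{\omega\in\mathcal{W}}w_\omega$, and \eqref{eq:s} holds in all four cases.

It remains to check where these chains lie. The corner $P_\omega$ is used only when $u_\omega\notin\lambda$, and $K_\omega$ only when $w_\omega\neq0$. So every corner that is used satisfies (R4a). Corners are extreme points of $D$, so a simplex in $D$ contains a corner only as a vertex. By (R3) and (R4b), $s_\lambda(a_1a_2)$ therefore lies in $X_{\lambda a_1a_2}$. A diagonal wall through $x_\omega$ is used only when $u_\omega\in\lambda$, and in particular never when $\lambda=v$. By (R3), (R4c), and (R4d), $s_\lambda(a_i)$ therefore lies in $X_{\lambda a_i}$. Finally, the first expression in \eqref{eq:zero} involves no $R$-vertex and the second involves no $L$-vertex. So $s_\lambda(1)$ is a combination of corners that were used above, and it lies in $X_\lambda$.
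\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:binomial}]
By Lemmas \ref{lem:M12} and \ref{lem:M3}, we need only construct $c$. Choose points $O^\epsilon\in\Int B^\epsilon$. The faces $\tau\rho$ for which $\tau$ is not large form a subcomplex of $\overline{\Delta}$. On this subcomplex we define, for $u,u'\in U$ and with all sums taken over $\omega\in\mathcal{W}$,
\begin{align*}
c(\rho)&=\textstyle\sum j_\omega(\rho),\\
c(v\rho)&=s_v(\rho),\\
c(u\rho)&=\textstyle\sum M_\omega^{\omega(u)}\,j_\omega(\rho),\\
c(uu'\rho)&=\textstyle\sum w_\omega(uu')\,(M^0_\omega O^0+O^1M^1_\omega)\,j_\omega(\rho)+(O^0-O^1)\,s_{uu'}(\rho).
\end{align*}
In particular $c(1)=|\mathcal{W}|=\binom{n}{m}$.

We check that $c$ commutes with $\partial$. For the first and third lines this holds because each $j_\omega$ is a chain map. For the second it is \eqref{eq:s} with $\lambda=v$. For the fourth, \eqref{eq:s} gives
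\[
\partial\big[(O^0-O^1)s_{uu'}(\rho)\big]=(O^0-O^1)\,s_{uu'}(\partial\rho)-\sum w_\omega(uu')(O^0-O^1)\,j_\omega(\rho),
\]
while $\partial(M^0_\omega O^0+O^1M^1_\omega)=(O^0-O^1)+(M^1_\omega-M^0_\omega)$. Therefore
\[
\partial c(uu'\rho)=\sum w_\omega(uu')(M^1_\omega-M^0_\omega)\,j_\omega(\rho)+c(uu'\,\partial\rho).
\]
By \eqref{eq:leaf}, the sum on the right equals $c(u'\rho)-c(u\rho)$, as required.

Next we check that $c(\tau\rho)$ lies in $X_{\tau\rho}$. For the first three lines this follows from (R2), (R3), and Lemma \ref{lem:planar}. In the fourth, if $w_\omega(uu')\neq0$ then $uu'$ meets both $U^0_\omega$ and $U^1_\omega$, so that $M^\epsilon_\omega j_\omega(\rho)$ lies in $X_{uu'\rho}\cap B^\epsilon$ for both values of $\epsilon$. The chain $s_{uu'}(\rho)$ lies in these two sets as well. Coning from $O^\epsilon$ adds only points of $\Int B^\epsilon$, which belong to $X_{uu'\rho}$ by (R1).

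Finally, if $\tau$ is large, then $X_{\tau\rho}$ contains $\Int B$ by (R1) and (R4). We extend $c$ over these faces, in order of increasing dimension, by setting $c(\tau\rho)=O^0\,c(\partial(\tau\rho))$. The chain $c(\partial(\tau\rho))$ is a cycle, and it lies in $X_{\tau\rho}$ by (M1). Its cone therefore has the correct boundary and lies in $X_{\tau\rho}$. This proves (M4).
\end{proof}

\section{Topological Realization}\label{sec:top}

We now prove Theorem \ref{thm:realize}. Fix a model of degree $1$, and assume that $q\geq4$.

A map from a finite simplicial complex to $\R^3$ is \emph{generic} if it is affine on each simplex and the coordinates of the images of the vertices are algebraically independent over $\mathbb{Q}$. We use the usual codimension count: under a generic map, pairwise disjoint simplices $t_1,\ldots,t_q$ have no common image point if
\begin{equation}\label{eq:generic}
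\sum_{i=1}^q\max\{0,\,3-\dim t_i\}\geq4 .
\end{equation}

\subsection{Simply Connected Carriers}
We first enlarge the supports of the chains $c(\sigma)$ until they are simply connected. Inside $B$, condition (M2) prevents new Tverberg points. Outside $B$, we add only cells of dimension at most two, so general position prevents them.

\begin{lemma}\label{lem:carrier}
There exist a finite simplicial complex $Z$, simply connected subcomplexes $Z_\sigma$ indexed by the non-empty faces of $\Delta$, and a continuous map $g':Z\to\R^3$, such that:
\begin{itemize}
\item[(a)] $Z_\sigma\subseteq Z_{\sigma'}$ whenever $\sigma\subseteq\sigma'$;
\item[(b)] $c(\sigma)$ is a simplicial chain of $Z_\sigma$;
\item[(c)] $g'(Z_{\sigma_1})\cap\cdots\cap g'(Z_{\sigma_q})=\emptyset$ whenever $\sigma_1,\ldots,\sigma_q$ are pairwise disjoint.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Y_\sigma$ be the abstract simplicial complex generated by the monomials of the chains $c(\sigma')$ with $\sigma'\subseteq\sigma$, and let $Y=\bigcup_\sigma Y_\sigma$. The vertices of $Y$ are points of $\R^3$, so affine extension gives a map $g:Y\to\R^3$. By (M1) and (M4) we have $g(Y_\sigma)\subseteq X_\sigma\subseteq B$.

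We define $Z_\sigma$ by induction on $\dim\sigma$, and extend $g$ over it so that $g(Z_\sigma)\subseteq\Omega_\sigma$. Let
\[
Z'_\sigma=Y_\sigma\cup\bigcup_{\emptyset\neq\sigma'\subsetneq\sigma}Z_{\sigma'},
\]
and obtain $Z_\sigma$ by attaching to $Z'_\sigma$ the cone over its $1$-skeleton, with a new apex $o_\sigma$. The $1$-skeleton of $Z_\sigma$ lies in this cone, so $Z_\sigma$ is simply connected. We have $g(Z'_\sigma)\subseteq\Omega_\sigma$ by (M1), and (M3) allows us to extend $g$ continuously over the cone within $\Omega_\sigma$.

Let $Z=\bigcup_\sigma Z_\sigma$. Properties (a) and (b) are clear. A simplex of $Z_\sigma$ which is not in $Y$ has dimension at most two and contains a vertex $o_{\sigma'}$ with $\sigma'\subseteq\sigma$, and $Z_\sigma$ contains no other apex. Hence
\begin{equation}\label{eq:meet}
Z_\sigma\cap Z_{\sigma'}\subseteq Y\qquad\text{whenever }\sigma\cap\sigma'=\emptyset .
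\end{equation}

For pairwise disjoint $\sigma_1,\ldots,\sigma_q$, the compact sets $B,g(Z_{\sigma_1}),\ldots,g(Z_{\sigma_q})$ have empty intersection by (M2). So there is a $\delta>0$, valid for all such tuples, such that no point is at distance less than $\delta$ from all $q+1$ sets. Subdivide $Z$ so that the $g$-image of each simplex has diameter less than $\delta/2$. Let $g'$ be a generic map on this subdivision which differs from $g$ by less than $\delta/2$ at each vertex. Then $|g'(z)-g(z')|<\delta$ whenever $z$ and $z'$ lie in a common simplex of the subdivision.

Suppose that (c) fails, so that some point $y$ lies in $g'(t_i)$ for simplices $t_i\subseteq Z_{\sigma_i}$ of the subdivision, $1\leq i\leq q$. Then $y$ is at distance less than $\delta$ from each $g(Z_{\sigma_i})$, and hence at distance at least $\delta$ from $B$. Since $g(Y)\subseteq B$, no $t_i$ meets $Y$. The $t_i$ therefore have dimension at most two, and they are pairwise disjoint by \eqref{eq:meet}. As $q\geq4$, they satisfy \eqref{eq:generic}, which is a contradiction.
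\end{proof}

\subsection{From Chains to Maps}
Let $\Delta^{(3)}$ denote the $3$-skeleton of $\Delta$. The next step uses the assumption that the degree is $1$.

\begin{lemma}\label{lem:hurewicz}
There is a continuous map $\phi:\Delta^{(3)}\to Z$ with $\phi(\sigma)\subseteq Z_\sigma$ for every non-empty face $\sigma$ of $\Delta^{(3)}$.
\end{lemma}

\begin{proof}
We construct a cellular map $\phi$ on the $2$-skeleton, together with chains $h(\sigma)\in C_{\dim\sigma+1}(Z_\sigma)$, such that
\begin{equation}\label{eq:homotopy}
\phi_\#(\sigma)-c(\sigma)=\partial h(\sigma)+h(\partial\sigma).
\end{equation}
For the empty simplex this holds with $h(1)=0$, because $c(1)=1$.

Suppose that $0\leq\dim\sigma\leq2$ and that $\phi$ and $h$ are defined on $\partial\sigma$. Since $Z_\sigma$ is simply connected, $\phi$ extends to a cellular map $\sigma\to Z_\sigma$. By \eqref{eq:homotopy} for $\partial\sigma$, the chain
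\[
\zeta=\phi_\#(\sigma)-c(\sigma)-h(\partial\sigma)
\]
is a reduced cycle of $Z_\sigma$. If $\dim\sigma\leq1$, it is a boundary. If $\dim\sigma=2$, we use the Hurewicz isomorphism $\pi_2(Z_\sigma)\cong H_2(Z_\sigma)$ (see, e.g., \cite[Theorem 4.32]{Ha}). It lets us alter $\phi$ in the interior of $\sigma$ by a sphere in the class $-[\zeta]$, after which $\zeta$ is again a boundary. In either case we choose $h(\sigma)$ with $\partial h(\sigma)=\zeta$.

If $\dim\sigma=3$, then \eqref{eq:homotopy} gives $\phi_\#(\partial\sigma)=\partial\big(c(\sigma)+h(\partial\sigma)\big)$. Thus the sphere $\phi|_{\partial\sigma}$ is null-homologous in $Z_\sigma$. By the Hurewicz theorem it is null-homotopic there, so $\phi$ extends over $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realize}]
By Lemmas \ref{lem:carrier} and \ref{lem:hurewicz}, the map $g'\circ\phi:\Delta^{(3)}\to\R^3$ has no Tverberg partition. We pass to the full simplex as in \cite[Section 2]{SZ}. Extend this map continuously to $\Delta$, and approximate the extension by a generic map $f$ on a fine subdivision. If the approximation is close enough, then by compactness $f$ has no Tverberg partition in $\Delta^{(3)}$.

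Now let $\sigma_1,\ldots,\sigma_q$ be pairwise disjoint faces with $|\sigma_1|\geq5$. The other $m$ faces have at most $4m-4$ vertices in total, so
\[
\sum_{i=2}^q(3-\dim\sigma_i)=4m-\sum_{i=2}^q|\sigma_i|\geq4 .
\]
Any simplices $t_i\subseteq\sigma_i$ of the subdivision are therefore pairwise disjoint and satisfy \eqref{eq:generic}. Hence $f$ has no Tverberg partition at all.
\end{proof}

\subsection{Concluding Remarks}
Theorem \ref{thm:binomial} is arithmetically optimal. If $q\geq4$ is a power of the prime $p$, then $\binom{q}{1},\ldots,\binom{q}{q-1}$ have greatest common divisor $p$ \cite{Ra}, so by \eqref{eq:vdm} our construction gives a model of degree $p$. By Theorems \ref{thm:TT} and \ref{thm:realize}, there is none of degree $1$. Thus for $q\geq4$, the degrees of models form the group $p\Z$ if $q$ is a power of $p$, and all of $\Z$ otherwise.

We do not know the exact value of $T(q,3)$ for non-prime-powers. In the first case, \eqref{eq:T} and the upper bound of \cite[Theorem 5.1]{BFZ} give $21\leq T(6,3)\leq23$.

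The only cases of Conjecture \ref{conj} left open are those with $d=2$ and $q$ not a prime power. Our argument does not decide them. The construction of Section \ref{sec:pascal} needs room on both sides of the polygon $D$, and the disks attached in Lemma \ref{lem:carrier} are harmless only because they have positive codimension.

\end{document}
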